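# Incoherent correlation matrices extend to sum-of-squares pseudoexpectations of polynomial degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a correlation matrix with spectrum in $[\alpha,L]$ and off-diagonal entries at most $\varepsilon$ in absolute value. We prove that $M$ is the second-moment matrix of a degree-$2d$ pseudoexpectation on the hypercube whenever $d\le c\,\alpha^2(\varepsilon L)^{-1/10}$. No other hypothesis is needed, and the bound does not depend on the dimension. Consequently, sum-of-squares of degree $k^{\Omega(1)}$ does not asymptotically beat the spectral bound for Max-Cut on random $k$-regular graphs. The same construction shows that sum-of-squares of polynomial degree cannot certify that a random subspace of $\mathbb R^N$ of dimension $N^{1/2+\tau}$ is far from the hypercube.

## 1. Introduction

A *degree-$2d$ pseudoexpectation* is a linear functional $\tilde{\mathbb E}$ on real polynomials of degree at most $2d$ in $x_1,\dots,x_N$ such that
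$$\tilde{\mathbb E}[1]=1,\qquad \tilde{\mathbb E}[(x_i^2-1)f]=0,\qquad \tilde{\mathbb E}[f^2]\ge0$$
whenever the degrees permit. The degree-$2d$ sum-of-squares (SoS) relaxation of a maximization problem on $\{\pm1\}^N$ maximizes over these functionals.

A *correlation matrix* is a positive semidefinite (psd) matrix $M$ with unit diagonal. It *extends to degree $2d$* if $M=\tilde{\mathbb E}[xx^\top]$ for some degree-$2d$ pseudoexpectation. Throughout, $\alpha,L,\varepsilon$ are positive numbers with
$$\alpha I\preceq M\preceq LI,\qquad |M_{ij}|\le\varepsilon\quad(i\ne j).\tag{1}$$
In particular, $\alpha\le1\le L$.

### Previous results

**General extension theorems.** Mohanty, Raghavendra and Xu [MRX] showed that when $\varepsilon\cdot\mathrm{poly}(L)$ is small, a small perturbation of $M$ extends to degree 4.

The main theorem of Kunisky [K] extends $M$ to degree $2d$ if
$$\lambda_{\min}(M)\ge(12d)^{32}\|M\|^5\,\epsilon(M;2d)^{1/d}.$$
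Here $\epsilon(M;2d)$ is a sum of five incoherence quantities. It is at least $\max_{i\ne j}|M_{ij}|$, which limits $d$ to $O(\log(1/\varepsilon)/\log\log(1/\varepsilon))$. It is also at least $\|M\circ M-I\|$, where $\circ$ is the entrywise product. This excludes rescaled low-rank projections, the matrices needed for integrality gaps. For those, [K] reaches degree 6 and asks whether degree $\omega(1)$ is possible.

**Random subspaces.** Ghosh, Jeronimo, Jones, Potechin and Rajendran [GJJPR] proved that SoS of degree $N^{\Omega(\tau)}$ cannot refute that a uniformly random subspace of dimension $N^{2/3+\tau}$ contains a Boolean vector. They deduced a lower bound of degree $N^{\Omega(1)}$ for the Sherrington–Kirkpatrick (SK) model. Their proof needs independent random inputs. They conjectured that dimension $N^{1/2+\tau}$ suffices, and that independence can be relaxed, for example to eigenspaces of random graphs (see also [R, §8.2.2]).

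**Max-Cut.** In a random $k$-regular graph, the maximum cut contains a fraction $\frac12+(P_*+o_k(1))/\sqrt k$ of the edges, where $P_*\approx0.763$ [DMS]. The spectral bound is $\frac12+\sqrt{k-1}/k+o(1)$. As $k\to\infty$, SoS is known to do no better than this at degree 2 [MS] and degree 4 [MRX]. I know of no such result at higher degree. The higher-degree bounds for sparse graphs in [KPX, X] concern independent sets.

### New results

**Theorem 1.** *There is an absolute constant $c>0$ such that every correlation matrix satisfying (1) and*
$$\varepsilon L\le c\,(\alpha^2/d)^{10}$$
*extends to degree $2d$.*

This removes four of the five incoherence conditions of [K], including the one that excludes low rank. It also raises the degree from sublogarithmic to polynomial in $1/\varepsilon$. For all $d$ above an absolute constant, the hypothesis of [K] implies ours.

For a singular matrix $M$, one applies the theorem to $(1-\alpha)M+\alpha I$. Thus every sequence of correlation matrices with $\varepsilon L\to0$ extends to degree $\omega(1)$ after such an adjustment with $\alpha\to0$. This answers the question of [K]. Section 8 shows that the adjustment is necessary in general.

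For random Gram matrices we can go beyond the condition $\varepsilon L\ll1$.

**Theorem 2.** *Let $r=r(N)\le N$, and let $M^\star$ be the Gram matrix of $N$ independent uniformly random unit vectors in $\mathbb R^r$. With probability $1-o(1)$, the matrix $(1-\alpha)M^\star+\alpha I$ extends to degree $2d$ for all $\alpha\in(0,\frac12]$ and $d\ge1$ such that*
$$\frac{\sqrt N\log^2N}{r}\le(\alpha^2/d)^{10}.$$

**Corollary 3.** *There is an absolute constant $c>0$ with the following property. Fix $k\ge3$, $\eta\in(0,1)$ and $1\le d\le c\,\eta^3k^{1/20}$. Consider any sequence of $k$-regular graphs with $N\to\infty$ vertices and $o(N)$ cycles of each fixed length. The degree-$2d$ SoS value of Max-Cut, as a fraction of the edges, is at least*
$$\frac12+(1-2\eta)\frac{\sqrt{k-1}}k-o(1).$$
*In particular, this holds with high probability for random $k$-regular graphs.*

**Corollary 4.** *Each of the following holds with probability $1-o(1)$.*

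*(a) Fix $\tau\in(0,\frac12)$. Let $P_U$ project onto a uniformly random subspace of $\mathbb R^N$ of dimension at least $N^{1/2+\tau}$. Some pseudoexpectation of degree $2\lfloor N^{\tau/20}\rfloor$ has $\tilde{\mathbb E}[x^\top P_Ux]\ge(1-N^{-\tau/50})N$.*

*(b) Let $J$ be a GOE matrix with limiting spectrum $[-2,2]$. Some pseudoexpectation of degree $2\lfloor N^{1/20}/\log N\rfloor$ has $\tilde{\mathbb E}[x^\top Jx]\ge(2-o(1))N$.*

Part (a) reaches the dimension conjectured in [GJJPR], with value $1-o(1)$ as in the original formulation of [MRX]. The conjecture itself asks for value exactly 1, which we do not obtain. Part (b) is the SK theorem of [GJJPR] with an explicit exponent.

### Method

We write down the cumulant generating function of the pseudomoments. It consists of a Gaussian term, a quartic correction, and a term describing *rare large jumps* along the columns of $M-I$. The jumps supply positivity that absorbs most of the error terms. We then factor the generating function of the moment matrix into three positive kernels. All estimates are made on logarithms, in a submultiplicative norm.

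Comparing with a Gram matrix for the apolar (Fock) inner product, and removing one-sided terms, are ideas from [K]. The quartic correction plays the role of the corrections at degrees 4 and 6 in [KB, K].

We write $\|\cdot\|$ for Euclidean and operator norms. The letter $C$ and the constants in $\lesssim$ are absolute.

## 2. Kernels and a norm

Let $\mathcal A$ be the quotient of $\mathbb R[u_1,\dots,u_N]$ by all $u_i^2$ and all monomials of degree greater than $d$. Its basis is $\{u^S:|S|\le d\}$. A *kernel* is an element
$$K=\sum_{|S|,|T|\le d}K_{S,T}\,u^Sv^T$$
of the commutative algebra $\mathcal A\otimes\mathcal A$. **A prime always denotes the substitution of $v$ for $u$.** Kernels without constant term are nilpotent, so the power series below are finite sums.

A kernel is *psd* if $(K_{S,T})$ is symmetric and psd. Equivalently, $K=\sum_jf_jf_j'$ with $f_j\in\mathcal A$. Hence products of psd kernels are psd.

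Fix a column vector $\varphi$ over $\mathcal A$ with no constant terms, such that $u$ is a real linear image of $\varphi$. Put
$$\Phi=\bigoplus_{j=0}^d\lambda_j\varphi^{\otimes j},\qquad\lambda_j=\frac{d^{-j/2}}{3(j+1)}.$$
For an $m\times n$ matrix $E$ of kernels, define
$$\|E\|_\varphi=\inf\big\{\|\hat E\|:\ \hat E\text{ real},\ E=(I_m\otimes\Phi)^\top\hat E\,(I_n\otimes\Phi')\big\}.$$
Such a representation exists because every $u^S$ is a linear image of $\Phi$. The norm is invariant under $E(u,v)\mapsto E(v,u)^\top$. For a column vector $f$ over $\mathcal A$, write
$$|f|_\varphi=\|f^\top\|_\varphi=\|f'\|_\varphi.$$
So vectors in $u$ are measured as rows, and vectors in $v$ as columns.

**Lemma 5.** *Let $E,F,E_a$ be matrices of kernels, $P,Q$ real matrices, and $f,\tilde f$ columns over $\mathcal A$.*

1. $\|E+F\|_\varphi\le\|E\|_\varphi+\|F\|_\varphi$ *and* $\|EF\|_\varphi\le\|E\|_\varphi\|F\|_\varphi$.
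2. $\|PEQ\|_\varphi\le\|P\|\,\|E\|_\varphi\|Q\|$ *and* $\|P\|_\varphi\le9\|P\|$.
3. $\|\bigoplus_aE_a\|_\varphi\le\max_a\|E_a\|_\varphi$.
4. $|\varphi|_\varphi\le18\sqrt d$, $\ |Pf|_\varphi\le\|P\|\,|f|_\varphi$, *and* $|f\otimes\tilde f|_\varphi\le|f|_\varphi|\tilde f|_\varphi$.
5. *(Sum rule.)* $\|\sum_af_aE_a\tilde f_a'\|_\varphi\le|f|_\varphi|\tilde f|_\varphi\max_a\|E_a\|_\varphi$.

*Proof.* We first prove submultiplicativity. For $n\le d$,
$$\sum_{j=0}^n\frac{\lambda_j^2\lambda_{n-j}^2}{\lambda_n^2}=\frac{(n+1)^2}{9(n+2)^2}\sum_{j=0}^n\Big(\frac1{j+1}+\frac1{n-j+1}\Big)^2\le\frac49\cdot\frac{\pi^2}6<1.$$
Since $\varphi^{\otimes n}=0$ for $n>d$, it follows that $\Phi\otimes\Phi=T\Phi$ for a real matrix with $\|T\|\le1$. Given representations of $E$ and $F$,
$$(EF)_{ik}=\sum_{x,y,z,w}\Phi_x\Phi_z\Big(\sum_j\hat E_{(i,x),(j,y)}\hat F_{(j,z),(k,w)}\Big)\Phi_y'\Phi_w'.$$
View the bracket as a matrix with rows $(i,x,z)$ and columns $(k,y,w)$. It is the product of $\hat E\otimes I$ and $\hat F\otimes I$ through the index $(j,y,z)$, so its norm is at most $\|\hat E\|\|\hat F\|$. Substituting $T\Phi$ for $\Phi\otimes\Phi$ gives the claim.

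Subadditivity, (2), (3) and the first two claims of (4) follow directly from the definition. The rest follow from
$$(f\otimes\tilde f)^\top=f^\top(I\otimes\tilde f^\top),\qquad\sum_af_aE_a\tilde f'_a=(f^\top\otimes I)\Big(\bigoplus_aE_a\Big)(\tilde f'\otimes I).\qquad\square$$

**Lemma 6.** *If a kernel $E$ is symmetric in $u,v$ and $\|E\|_\varphi\le\frac12$, then $\exp(\varphi^\top\varphi'+E)$ is psd.*

*Proof.* Let $F=e^E-1$. Then $\|F\|_\varphi\le e^{1/2}-1<1$, so $F$ has a representation with $\|\hat F\|\le1$. Let $\ell$ be a linear functional on $\mathcal A$, and put $T_n=\ell(\varphi^{\otimes n})$, which vanishes for $n>d$. Then
$$(\ell\otimes\ell)\big(e^{\varphi^\top\varphi'}\big)=\sum_n\frac{\|T_n\|^2}{n!}=:Q.$$
Using $1/n!\le d^j/(n+j)!$ for $n+j\le d$, we get
$$\big|(\ell\otimes\ell)\big(Fe^{\varphi^\top\varphi'}\big)\big|\le\sum_n\frac{\|\ell(\Phi\otimes\varphi^{\otimes n})\|^2}{n!}=\sum_{n,j}\frac{\lambda_j^2\|T_{n+j}\|^2}{n!}\le Q\sum_j\lambda_j^2d^j\le Q.$$
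Hence $(\ell\otimes\ell)\big((1+F)e^{\varphi^\top\varphi'}\big)\ge0$. $\square$

## 3. The construction

Let $M$ satisfy (1), and put $A=M-I$. Then $A_{ii}=0$ and $\|Ae_i\|^2\le(M^2)_{ii}\le L$.

Let $\kappa\in(0,1)$ be a sufficiently small absolute constant. Implied constants never depend on $\kappa$. Set
$$B=\sqrt d/\alpha\ge1,\qquad\delta=\kappa B^{-5},\qquad\vartheta=\kappa^3B^{-20}.$$
Define vectors $t$ and $g$ over $\mathcal A$ by
$$t=Au,\qquad g_a=u_at_a.$$
Note that $u_ag_a=0$ and $g_a^2=0$.

### 3.1 Auxiliary vectors and matrices

Put
$$\theta=1-\tfrac\alpha{10},\quad\beta=\tfrac\alpha2,\quad\gamma=1-\beta,\quad b=\frac{\theta^2}{\gamma^2},\quad\chi=2\theta^2+\frac{\theta\beta}\gamma,\quad\omega=1-\frac2\chi.$$
Then $2+\alpha/20\le\chi\le3$, so $\alpha/60\le\omega\le1$. Let $M_0=A+\gamma I\succeq\frac\alpha2I$.

In $\mathbb R^N\oplus\mathbb R^N$, define
$$w_a=(\sqrt\theta M_0^{1/2}e_a,\,0),\qquad n_a=(\sqrt\theta M_0^{1/2}e_a,\,\sqrt\beta e_a),$$
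$$m_a=\frac{w_a+n_a}\gamma,\qquad H_a=\frac{w_an_a^\top+n_aw_a^\top}\gamma.$$
All of these have norm $O(1)$. The matrix $\mathbf m$ with columns $m_a$ satisfies $\mathbf m^\top\mathbf m\preceq16M$. Put
$$p=\sum_au_an_a,\qquad X=\sum_ag_aH_a.$$

We have $\langle w_a,w_c\rangle=\langle w_a,n_c\rangle=\theta(M_0)_{ac}$ and $\langle n_a,n_c\rangle=\theta(M_0)_{ac}+\beta\mathbf 1_{a=c}$. These inner products and $u_a^2=0$ give
$$p^\top p'=u^\top Mv-(1-\theta)u^\top M_0v,\qquad\tfrac12p^\top H_ap=\chi g_a+\frac{\theta^2}\gamma t_a^2,\tag2$$
$$\tfrac12\operatorname{Tr}(H_aH_c)=\chi\mathbf 1_{a=c}+2bA_{ac}^2,\tag3$$
$$H_aH_c=\theta A_{ac}m_am_c^\top\quad(a\ne c),\qquad g_aH_ap=\theta u_at_a^2\,m_a.\tag4$$
Consequently $Y:=X'X$ splits as $Y=Y_0+Y_1$, where
$$Y_0=\sum_ag_aH_a^2g_a',\qquad Y_1=\theta\,\mathbf m\Omega\mathbf m^\top,\qquad\Omega_{ac}=g_a'A_{ac}g_c.$$

### 3.2 Jumps

Put $\sigma=\delta B/\sqrt L$ and $\Delta=B^8/(\kappa\sigma)$. For $j\in\{\pm1,\dots,\pm d\}$, define
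$$s_j=j\Delta,\qquad\pi_j=\frac{\sigma^2}{2ds_j^2},\qquad\psi_{a,j}=\sqrt{\pi_j}\,(e^{s_jt_a}-1).$$
Thus $\sum_j\pi_js_j^2=\sigma^2$. From now on, we take
$$\varphi=\big(\sqrt{1-\theta}\,M_0^{1/2}u,\ \ \sqrt{\omega/2}\operatorname{vec}X,\ \ \psi\big).\tag5$$

**Lemma 7.** *The quantities $|u|_\varphi$, $|p|_\varphi$, $|\operatorname{vec}X|_\varphi$, $|g|_\varphi$, $|\psi|_\varphi$ and each $|t_a|_\varphi$ are $O(B)$. Moreover,*
$$|t|_\varphi\lesssim\sqrt LB,\qquad|(t_a^2)_a|_\varphi\lesssim\kappa B^{-6},\qquad\|\Omega\|_\varphi\lesssim\varepsilon B^2.$$

*Proof.* By Lemma 5(4), $|\psi|_\varphi\lesssim\sqrt d$, and both $|M_0^{1/2}u|_\varphi$ and $|\operatorname{vec}X|_\varphi$ are $O(\sqrt{d/\alpha})$. Since $M_0\succeq\frac\alpha2I$, the bounds for $u$ and $p$ follow. The bounds for $t_a$ and $t$ follow from $t=M_0u-\gamma u$, since $\|M_0^{1/2}e_a\|\le1$ and $\|M_0^{1/2}\|\le\sqrt L$.

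The Gram matrix in (3) equals $2b\,M_0\circ M_0+(\theta\beta/\gamma)I\succeq0.45\alpha I$. So $g$ is the image of $\operatorname{vec}X$ under a real matrix of norm $O(\alpha^{-1/2})$, and $|g|_\varphi\lesssim B$.

For a polynomial $f$ of degree at most $2d$, Lagrange interpolation at $-d,\dots,d$ gives the central difference formula
$$\partial^2f(0)=\sum_{0<|j|\le d}c_j\big(f(j)-f(0)\big),\qquad c_j=\frac{2(-1)^{j+1}(d!)^2}{j^2(d-j)!(d+j)!}.$$
Note that $|c_j|\le2/j^2$. Apply this to $f(x)=e^{x\Delta t_a}$, a polynomial of degree at most $d$ over $\mathcal A$. It gives
$$t_a^2=\Delta^{-2}\sum_jc_j\pi_j^{-1/2}\psi_{a,j}.$$
As $\sum_jc_j^2/\pi_j\lesssim d\Delta^2/\sigma^2$, we obtain $|(t_a^2)_a|_\varphi\lesssim d/(\Delta\sigma)\le\kappa B^{-6}$.

Finally, $\Omega=(I\otimes g^\top)P(I\otimes g')$, where $P$ has entry $A_{ac}$ in row $(a,c)$ and column $(c,a)$, and zeros elsewhere. This is a weighted permutation matrix, so $\|P\|\le\varepsilon$. $\square$

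### 3.3 The pseudoexpectation

Both theorems follow from one criterion.

**Proposition 8.** *The matrix $M$ extends to degree $2d$ if the following hold.*

- **(H1)** $\varepsilon\sqrt L\le\vartheta$.
- **(H2)** *There is a real symmetric matrix $\Gamma$ with*
$$\|\Gamma-A\circ A\|\le\vartheta,\qquad\max_{a,c}|\Gamma_{ac}|\le\vartheta^2/L,\qquad\max_a|(\Gamma g)_a|_\varphi\le\vartheta B/\sqrt L.$$
- **(H3)** $\|Y_1\|_\varphi\le\vartheta B^2$.

We assume (H1)–(H3) until the end of Section 5. For ordinary commuting variables $h_1,\dots,h_N$, let $G_a(h)=h_a(Ah)_a$, and define
$$W_1(h)=\sum_{a,j}\pi_j\big(e^{s_j(Ah)_a}-1\big)-\frac{\sigma^2}2h^\top A^2h,$$
$$W_2(h)=b(1+\omega)\,G(h)^\top\Gamma G(h),$$
$$W(h)=\tfrac12h^\top Ah+W_1(h)+W_2(h).$$
Our functional is
$$\tilde{\mathbb E}[x^S]=\Big(\prod_{i\in S}\partial_i\Big)e^W\Big|_{h=0}\qquad(S\subseteq[N]),\tag6$$
extended to all polynomials by the rule $x_i^2=1$.

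Both $W_1$ and $W_2$ have only terms of degree at least 4. Hence $\tilde{\mathbb E}[1]=1$ and $\tilde{\mathbb E}[xx^\top]=M$. It remains to prove that the kernel
$$K=\sum_{|S|,|T|\le d}\tilde{\mathbb E}[x^Sx^T]\,u^Sv^T$$
is psd.

Below, $O(\kappa)$ denotes a kernel of $\varphi$-norm $\lesssim\kappa$. We will compare two logarithms with the kernel
$$\Psi=u^\top Mv-2g^\top g'+2b(1+\omega)\,g^\top(A\circ A)g'+\psi^\top\psi'.$$

## 4. A positive comparison kernel

Let $\zeta$ be a vector of $2N$ new variables. Write
$$f(\zeta)=\exp\big(p^\top\zeta-\tfrac12\zeta^\top X\zeta\big)=\sum_\nu f_\nu\zeta^\nu,\qquad f_\nu\in\mathcal A.$$
The kernel
$$K_0=f(\partial_\zeta)f'(\zeta)\big|_{\zeta=0}=\sum_\nu\nu!\,f_\nu f_\nu'$$
is psd. The classical formula for the inner product of two Gaussians in Fock space gives
$$\log K_0=\sum_{k\ge0}\Big(p^\top Y^kp'-\tfrac12p^\top Y^kX'p-\tfrac12p'^\top XY^kp'\Big)+\sum_{k\ge1}\frac{\operatorname{Tr}Y^k}{2k}.\tag7$$

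To verify (7), expand both exponentials and match derivatives with variables. This gives a sum over bipartite graphs. The left vertices are $p$ (degree 1) and $-X$ (degree 2), and the right vertices are $p'$ and $-X'$. The logarithm is the sum over connected graphs. These are the three kinds of paths and the cycles in (7), with the displayed symmetry factors.

**Lemma 9.** $\log K_0+\varphi^\top\varphi'=\Psi+O(\kappa)$.

*Proof.* *Main terms.* By (2) and (3), the paths with $k=0$ and the cycle with $k=1$ sum to
$$u^\top Mv-(1-\theta)u^\top M_0v-\chi g^\top g'+2b\,g^\top(A\circ A)g'-\frac{\theta^2}\gamma\sum_a\big(g_at_a'^2+t_a^2g_a'\big).$$
The last sum is $O(\kappa)$ by Lemma 7. By (3) and (5),
$$\varphi^\top\varphi'=(1-\theta)u^\top M_0v+\omega\chi g^\top g'+2b\omega\,g^\top(A\circ A)g'+\psi^\top\psi'.$$
Since $\chi(1-\omega)=2$, these two expressions add up to $\Psi+O(\kappa)$. It remains to bound the other terms of (7).

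*Powers of $Y$.* The sum rule gives $\|Y_0\|_\varphi\lesssim B^2$. Since $g_a^2=0$,
$$Y_0^2=\sum_{a\ne c}g_ag_c\,H_a^2H_c^2\,g_a'g_c'.$$
So $\|Y_0^2\|_\varphi\lesssim\varepsilon B^4$, by (4) and the sum rule. With (H3), we get $\|Y\|_\varphi\lesssim B^2$ and $\|Y^2\|_\varphi\le C\vartheta B^4\le\frac12$. Therefore
$$\sum_{k\ge0}\|Y^k\|_\varphi\lesssim B^2,\qquad\sum_{k\ge2}\|Y^k\|_\varphi\lesssim\vartheta B^6.\tag8$$

*Paths with $k\ge1$.* By (4),
$$p^\top Y_0=\theta\sum_au_at_a^2\,(m_a^\top H_a)\,g_a'.$$
This has norm $\lesssim B\cdot\kappa B^{-6}\cdot B$. Also $\|p^\top Y_1\|_\varphi\lesssim\vartheta B^3$. Thus $\|p^\top Y\|_\varphi\lesssim\kappa B^{-4}$.

Next, $\|p'\|_\varphi\lesssim B$, and $X'p=(I\otimes p^\top)\operatorname{vec}X'$ has norm $\lesssim B^2$. By (8), the first two families of paths contribute at most $C\kappa B^{-4}\cdot B^2\cdot B^2=C\kappa$. The third family is obtained from the second by exchanging $u$ and $v$, so it obeys the same bound.

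*Cycles with $k\ge2$.* We have $\operatorname{Tr}Y^k=\operatorname{Tr}(XY^{k-1}X')$. For any matrix $F$ of kernels,
$$\|\operatorname{Tr}(XFX')\|_\varphi=\|(\operatorname{vec}X)^\top(I\otimes F)\operatorname{vec}X'\|_\varphi\lesssim B^2\|F\|_\varphi.$$
So the cycles with $k\ge3$, together with $\operatorname{Tr}(XY_1X')$, have total norm $\lesssim\vartheta B^8$.

The only remaining term is $\operatorname{Tr}(XY_0X')$. By $g_a^2=0$ and (4), it equals
$$\sum_ag_a\,(g^\top P_ag')\,g_a',\qquad(P_a)_{ij}=\theta^2\|m_a\|^2A_{ai}A_{aj}\langle m_i,m_j\rangle.$$
Since $\|P_a\|\lesssim\varepsilon^2L\le\vartheta^2$, its norm is $\lesssim\vartheta^2B^4$. $\square$

## 5. The moment kernel

In this section, all derivatives of $W$, $W_1$, $W_2$ and $G$ are evaluated at $h=u+v$.

**Lemma 10.** *Let $\partial_{\mathbf i}=\partial_{i_1}\cdots\partial_{i_k}$, with $k\ge1$ and repetitions allowed. Then*
$$\|\partial_{\mathbf i}(W_1+W_2)\|_\varphi\lesssim B^2\delta^k.\tag9$$
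*Moreover,*
$$u^\top v+W(u+v)-W(u)-W(v)=\Psi+2g^\top g'+O(\kappa).\tag{10}$$

*Proof.* *The term $W_1$.* By (H1),
$$|s_jA_{ai}|\le d\Delta\varepsilon\le\kappa^{-2}B^{14}\varepsilon\sqrt L\le\delta.$$
Put $c_{a,j}=\prod_{l=1}^k(s_jA_{ai_l})$. Using $\|Ae_i\|^2\le L$ and $\sigma^2L=\delta^2B^2$, we get
$$|c_{a,j}|\le\delta^k,\qquad\sum_{a,j}\pi_jc_{a,j}^2\le\delta^{2k}B^2,\qquad\Big|\sum_{a,j}\pi_jc_{a,j}\Big|\le\delta^kB^2.$$
For the last bound, the sum vanishes by symmetry when $k=1$, and Cauchy–Schwarz applies when $k\ge2$.

The derivative of the exponential part of $W_1$ is
$$\sum_{a,j}c_{a,j}\Big(\pi_j+\sqrt{\pi_j}\,(\psi_{a,j}+\psi_{a,j}')+\psi_{a,j}\psi_{a,j}'\Big).$$
By the three bounds above, its norm is $\lesssim B^2\delta^k$.

For $k=1$, the quadratic part of $W_1$ contributes $-\sigma^2(A(t+t'))_i$, of norm $\lesssim\sigma^2LB\le B^2\delta$. For $k=2$, it contributes a constant of size at most $\sigma^2L=B^2\delta^2$. This proves (9) for $W_1$. We also have
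$$W_1(u+v)-W_1(u)-W_1(v)=\psi^\top\psi'-\sigma^2t^\top t'=\psi^\top\psi'+O(\kappa).\tag{11}$$

*The term $W_2$.* Write $G(u+v)=g+g'+q$, where $q_a=u_at_a'+t_av_a$. The derivatives of $G$ are
$$\partial_iG_a=\mathbf 1_{a=i}(t_i+t_i')+A_{ia}(u_a+v_a),\qquad\partial_i\partial_jG_a=A_{ij}(\mathbf 1_{a=i}+\mathbf 1_{a=j}).$$
Let $E_a$ be any kernels of norm at most 1. Lemmas 5 and 7 give
$$\Big\|\sum_aq_aE_a\Big\|_\varphi\lesssim\sqrt LB^2,\quad\Big\|\sum_a(\partial_iG_a)E_a\Big\|_\varphi\lesssim\sqrt LB,\quad\Big\|\sum_a(\partial_i\partial_jG_a)E_a\Big\|_\varphi\le2\varepsilon.\tag{12}$$
For the middle bound, use $\sum_aA_{ia}u_aE_a=u^\top\operatorname{diag}(E_a)Ae_i$ and its analogue for $v$.

By (12) and (H2), the norms of individual coordinates satisfy:

- $O(\vartheta B/\sqrt L)$ for $\Gamma g$, $\Gamma g'$ and $\Gamma q$;
- $O(\vartheta^2B/\sqrt L)$ for $\Gamma\partial_iG$;
- $O(\vartheta^3)$ for $\Gamma\partial_i\partial_jG$.

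Apply the product rule to $G^\top\Gamma G$, and use (12) again on the factor carrying more derivatives. The derivatives of $W_2$ of orders $1,2,3,4$ then have norms $O(\vartheta B^2)$, $O(\vartheta^2B^2)$, $O(\vartheta^3B)$, $O(\vartheta^4)$, respectively. Higher derivatives vanish. Since $\vartheta\le\delta$, this proves (9).

Finally,
$$W_2(u+v)-W_2(u)-W_2(v)=b(1+\omega)\big(2g^\top\Gamma g'+q^\top\Gamma(2g+2g'+q)\big).$$
The term beginning with $q^\top$ has norm $\lesssim\vartheta B^3$, by (12). Replacing $\Gamma$ by $A\circ A$ in the first term costs $O(\vartheta B^2)$. Adding (11) and $u^\top v+u^\top Av=u^\top Mv$ proves (10). $\square$

**Lemma 11.** $\log K-W(u)-W(v)=\Psi+O(\kappa)$.

*Proof.* *An exact expansion.* Put $y_i=u_iv_i$ and $h=u+v$. Since $h_i^2=2y_i$ and $h_iy_i=y_i^2=0$,
$$1+y_i+h_ix_i=e^{y_i}(1-y_ix_i^2)e^{h_ix_i}.$$
The product over $i$ of the left side is $\sum_{S,T}u^Sv^Tx^{S\triangle T}$. Apply the linear functional $x^\nu\mapsto(\partial^\nu e^W)(0)$, which agrees with (6) on multilinear monomials. We obtain
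$$K=e^{u^\top v}\sum_{R\subseteq[N]}(-1)^{|R|}y^R\Big(\prod_{i\in R}\partial_i^2\Big)e^W.$$
By Faà di Bruno's formula,
$$\Big(\prod_{i\in R}\partial_i^2\Big)e^W=e^W\sum_{\mathcal P}\prod_{D\in\mathcal P}\partial_DW.$$
Here $\mathcal P$ ranges over partitions of $R\times\{1,2\}$, and $\partial_D=\prod_{(i,l)\in D}\partial_i$.

View $\mathcal P$ as a multigraph. Its vertices are the blocks, and each $i\in R$ is an edge joining the blocks of $(i,1)$ and $(i,2)$. Let $C_R$ be the sum of $\prod_D\partial_DW$ over those $\mathcal P$ whose multigraph is connected. Splitting into components and using $y_i^2=0$ gives
$$\log K=u^\top v+W(u+v)+\sum_{1\le|R|\le d}(-1)^{|R|}y^RC_R.\tag{13}$$

*Terms with $|R|=1$.* We have $C_{\{i\}}=\partial_i^2W+(\partial_iW)^2$ and $\partial_iW=t_i+t_i'+\partial_i(W_1+W_2)$. By (9), Lemma 7 and $A_{ii}=0$,
$$\|C_{\{i\}}-2t_it_i'\|_\varphi\lesssim\kappa B^{-6}+B^3\delta\lesssim\kappa B^{-2}.$$
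The sum rule gives
$$-\sum_iy_iC_{\{i\}}=-2g^\top g'+O(\kappa).\tag{14}$$

*Terms with $|R|=k\ge2$.* A singleton block has $\|\partial_DW\|_\varphi\lesssim B$. Since $\varepsilon\le\delta^2$, (9) shows that a larger block has
$$\|\partial_DW\|_\varphi\lesssim B^2\delta^{|D|}\le B^{-3}\delta^{|D|-1}.$$
A connected partition has at most $k+1$ blocks, so $\sum_D(|D|-1)\ge k-1$. In particular, some block is not a singleton, and at most $k$ blocks are singletons. There are at most $(2k)^{2k}$ partitions. Hence
$$\|C_R\|_\varphi\le C^k(2k)^{2k}B^{k-3}\delta^{k-1}.$$

Write the sum over $|R|=k$ as $1/k!$ times a sum over ordered tuples, and apply the sum rule with $u^{\otimes k}$. Since $k\le d$, we have $(2k)^{2k}/k!\le(8e)^kd^{k-1}$. Therefore
$$\Big\|\sum_{|R|=k}y^RC_R\Big\|_\varphi\le C^k(B^3d\delta)^{k-1}\le C^k\kappa^{k-1}.$$
For small $\kappa$, the sum over $k\ge2$ is $O(\kappa)$. Combining this with (10), (13) and (14) proves the lemma. $\square$

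**Proof of Proposition 8.** Let
$$E=\log K-W(u)-W(v)-\log K_0-\varphi^\top\varphi'.$$
This kernel is symmetric, and $\|E\|_\varphi\le C\kappa$ by Lemmas 9 and 11. Fix $\kappa$ small enough for the preceding arguments and for $C\kappa\le\frac12$. Then
$$K=\big(e^{W(u)}e^{W(v)}\big)\cdot K_0\cdot\exp(\varphi^\top\varphi'+E).$$
The first two factors are psd by construction, and the third is psd by Lemma 6. So $K$ is psd. $\square$

## 6. Proofs of the theorems

### Proof of Theorem 1

The hypothesis reads $\varepsilon L\le cB^{-20}$. Take $\Gamma=A\circ A$. Its entries are at most $\varepsilon^2$, and its rows have norm at most $\varepsilon\sqrt L$. By Lemma 7,
$$|(\Gamma g)_a|_\varphi\lesssim\varepsilon\sqrt LB,\qquad\|Y_1\|_\varphi\le\|\mathbf m\|^2\|\Omega\|_\varphi\lesssim\varepsilon LB^2.$$
So (H1)–(H3) hold once $c$ is a small enough multiple of $\kappa^3$. $\square$

### Proof of Theorem 2

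We may assume $r\ge\sqrt N\log^2N$, since otherwise the statement is vacuous. Let $V$ have the random unit vectors $z_1,\dots,z_N$ as columns. Put
$$\varepsilon_\star=\max_{a\ne c}|\langle z_a,z_c\rangle|,\qquad L_\star=\|V\|^2.$$
Standard sub-Gaussian tail bounds [V, Theorems 3.4.6 and 4.6.1] give $\varepsilon_\star^2\lesssim(\log N)/r$ and $L_\star\lesssim N/r$ with probability $1-o(1)$. They also give
$$\mathbb E\varepsilon_\star^4\lesssim(\log N)^2/r^2,\qquad\mathbb EL_\star^2\lesssim N^2/r^2.\tag{15}$$

Let $Z_a=z_az_a^\top-I/r$. Define a symmetric matrix $\mathcal G$ and a symmetric block matrix $\mathcal T$, both zero on the diagonal, by
$$\mathcal G_{ca}=\operatorname{Tr}(Z_aZ_c),\qquad\mathcal T_{ca}=Z_aZ_c\qquad(a\ne c).$$

**Lemma 12.** $\mu:=\mathbb E\|\mathcal G\|+\mathbb E\|\mathcal T\|\lesssim\rho$, *where* $\rho=\sqrt N(\log N)^{3/2}/r$.

*Proof.* Let $S\subseteq[N]$ be uniformly random. The matrix $\mathcal T$ is four times the average of its zero-padded submatrices $\mathcal T_{S^c,S}$, and likewise for $\mathcal G$. It suffices to prove, for each fixed $S$, that
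$$\mathbb E\|\mathcal T_{S^c,S}\|^2+\mathbb E\|\mathcal G_{S^c,S}\|^2\lesssim\rho^2(1+\mu).\tag{16}$$
Indeed, this gives $\mu^2\lesssim\rho^2(1+\mu)$, and $\rho\le1$.

We use the following inequality [T, Theorem 5.1] for independent psd $D\times D$ random matrices:
$$\mathbb E\Big\|\sum_aP_a\Big\|\lesssim\Big\|\sum_a\mathbb EP_a\Big\|+\log(2D)\,\mathbb E\max_a\|P_a\|.\tag{17}$$
Condition on $(z_i)_{i\notin S}$. The block columns $F_a=(Z_aZ_i)_{i\notin S}$, for $a\in S$, are then independent, and $\|\mathcal T_{S^c,S}\|^2=\|\sum_aF_aF_a^\top\|$.

Since $Z_a^2\preceq z_az_a^\top+I/r^2$ and $Z_iz_a=\langle z_i,z_a\rangle z_i-z_a/r$,
$$\|F_a\|^2=\Big\|\sum_{i\notin S}Z_iZ_a^2Z_i\Big\|\le2\varepsilon_\star^2L_\star+3N/r^2.$$
The fourth moments of the sphere give, for a fixed matrix $Q$,
$$\mathbb E[Z_aQZ_a]=\frac{(\operatorname{Tr}Q)I+Q^\top-(2/r)Q}{r(r+2)}.$$
So the $(i,j)$ block of the conditional mean of $F_aF_a^\top$ is
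$$\frac{\operatorname{Tr}(Z_iZ_j)I+Z_jZ_i-(2/r)Z_iZ_j}{r(r+2)}.$$
The three block matrices $(\operatorname{Tr}(Z_iZ_j)I)$, $(Z_jZ_i)$ and $(Z_iZ_j)$ have norms at most $1+\|\mathcal G\|$, $1+\|\mathcal T\|$ and $\|\sum_iZ_i^2\|\le L_\star+1$, respectively. Applying (17), taking expectations and using (15) proves (16) for $\mathcal T$.

For $\mathcal G$, each column has squared norm at most $N(\varepsilon_\star^2+1/r)^2$. Its conditional second-moment matrix has entries $2\operatorname{Tr}(Z_iZ_j)/(r(r+2))$, and hence norm at most $2(1+\|\mathcal G\|)/r^2$. Again (15) and (17) give (16). $\square$

By Markov's inequality, with probability $1-o(1)$,
$$\|\mathcal G\|+\|\mathcal T\|\le\rho_1:=\sqrt N(\log N)^{7/4}/r.$$
We work on this event and on the events bounding $\varepsilon_\star$ and $L_\star$. Then $M=(1-\alpha)M^\star+\alpha I$ satisfies (1) with $L=CN/r$ and $\varepsilon=C\sqrt{(\log N)/r}$. The hypothesis of the theorem gives $\rho_1=o(\vartheta)$, uniformly in $\alpha$ and $d$. We check the three conditions for large $N$.

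**(H1).** We have $\varepsilon\sqrt L\lesssim\rho_1$. Note also that $\sqrt{L/r}\lesssim\rho_1$.

**(H2).** Take $\Gamma=(1-\alpha)^2\mathbf 1\mathbf 1^\top/r$. Then $A\circ A-\Gamma=(1-\alpha)^2(\mathcal G-I/r)$ has norm $\lesssim\rho_1$, and $L|\Gamma_{ac}|\lesssim\rho_1^2$.

The Gram matrix $\chi I+2b\,A\circ A$ in (3) therefore dominates $2b\Gamma$. So $\bar g=\sum_ag_a$ is the image of $\operatorname{vec}X$ under a linear functional of norm $O(\sqrt r)$. Hence
$$|\bar g|_\varphi\lesssim\sqrt rB,\qquad\sqrt L\,|(\Gamma g)_a|_\varphi\lesssim\sqrt{L/r}\,B\lesssim\rho_1B.$$

**(H3).** Since $\mathbf m^\top\mathbf m\preceq16(V^\top V+I)$, we can write $\mathbf m=P_1V+P_2$ with $\|P_1\|,\|P_2\|\le4$. Lemma 7 then gives
$$\|Y_1\|_\varphi\lesssim\|V\Omega V^\top\|_\varphi+\varepsilon\sqrt LB^2.$$
Expanding $z_az_a^\top=Z_a+I/r$ yields
$$\begin{aligned}\frac{V\Omega V^\top}{1-\alpha}={}&(g^\top\otimes I)\,\mathcal T\,(g'\otimes I)+\frac{\bar g}rV\operatorname{diag}(g')V^\top+\frac{\bar g'}rV\operatorname{diag}(g)V^\top\\&-\frac{\bar g\bar g'}{r^2}I-\sum_ag_a\Big(\frac2rz_az_a^\top-\frac I{r^2}\Big)g_a'.\end{aligned}$$
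The first term has norm $\lesssim\rho_1B^2$, and the last two have norm $\lesssim B^2/r$. Next,
$$V\operatorname{diag}(g')V^\top=V\Big(\bigoplus_az_a^\top\Big)(g'\otimes I)$$
has norm $\lesssim\sqrt LB$. So the second term, and by symmetry the third, has norm $\lesssim\sqrt{L/r}\,B^2$. Altogether, $\|Y_1\|_\varphi\lesssim\rho_1B^2$.

Proposition 8 now proves Theorem 2. $\square$

## 7. Proofs of the corollaries

### Proof of Corollary 3

As in [MS, MRX], the degree-2 solution comes from the spectral edge of the infinite $k$-regular tree. Let $\mu_k$ be the spectral measure of the tree (the Kesten–McKay law), and put
$$\mathcal I=\big[-2\sqrt{k-1},\,-2(1-\eta)\sqrt{k-1}\big],\qquad\nu=\mu_k(\mathcal I).$$
The density of $\mu_k$ is at least $\sqrt{4(k-1)-x^2}/(2\pi k)$, so $\nu\gtrsim\eta^{3/2}$.

Let $\Pi$ be the spectral projection of the tree onto $\mathcal I$. Then $\Pi_{ii}=\nu=\sum_j\Pi_{ij}^2$. The entry $\Pi_{ij}$ depends only on the distance from $i$ to $j$, and every sphere of positive radius has at least $k$ vertices. Hence $|\Pi_{ij}|\le\sqrt{\nu/k}$ for $i\ne j$.

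We transfer these bounds to the finite graph. Let $J$ be its adjacency matrix and $P=\mathbf 1_{\mathcal I}(J)$. The empirical spectral distribution of $J$ converges to $\mu_k$ [M]. Given $\xi>0$, choose a polynomial $f$ with $\int(f-\mathbf 1_{\mathcal I})^2d\mu_k\le\xi^4$. Then
$$\|P-f(J)\|_F^2\le(\xi^4+o(1))N.$$
So all but $(\xi^2+o(1))N$ rows of $P-f(J)$ have norm at most $\xi$. For all but $o(N)$ vertices, the ball of radius $\deg f$ is a tree. At such a vertex, the row of $f(J)$ is a copy of the corresponding row on the infinite tree, which is within $\xi^2$ of a row of $\Pi$.

Letting $\xi\to0$ slowly, we obtain a set $S$ of $(1-o(1))N$ vertices such that, uniformly for distinct $i,j\in S$,
$$P_{ii}=\nu+o(1),\qquad|P_{ij}|\le\sqrt{\nu/k}+o(1).$$

Define $M^\star_{ij}=P_{ij}/\sqrt{P_{ii}P_{jj}}$ on $S\times S$, and complete $M^\star$ by an identity block. This is a correlation matrix with norm at most $(1+o(1))/\nu$ and off-diagonal entries at most $(1+o(1))/\sqrt{\nu k}$ in absolute value.

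The difference $M^\star-P/\nu$ is the sum of a matrix of norm $o(1)$ and a matrix of bounded norm and rank $o(N)$. Since $\operatorname{Tr}P=(\nu+o(1))N$,
$$\operatorname{Tr}(JM^\star)\le-2(1-\eta)\sqrt{k-1}\,N+o(N).$$

The matrix $M=(1-\eta)M^\star+\eta I$ satisfies (1) with $\alpha=\eta$ and $\varepsilon L\lesssim\eta^{-9/4}k^{-1/2}$. So Theorem 1 applies when $d\le c\eta^3k^{1/20}$. The fraction of edges cut by $x$ is $\frac12-x^\top Jx/(2kN)$. Its pseudoexpectation is at least
$$\frac12+(1-\eta)^2\frac{\sqrt{k-1}}k-o(1).\qquad\square$$

### Proof of Corollary 4

Write an $r\times N$ standard Gaussian matrix as $\sqrt r\,VD$, where $V$ has unit columns and $D$ is diagonal and positive. Its row space $U$ is uniformly distributed, and $\|D-I\|^2\lesssim(\log N)/r$ with high probability. Since
$$(I-P_U)V^\top=(I-P_U)(I-D)V^\top,$$
the matrix $M=(1-\alpha)V^\top V+\alpha I$ satisfies
$$\operatorname{Tr}\big((I-P_U)M\big)\le\Big(\alpha+\frac{C\log N}r\Big)N.\tag{18}$$

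For (a), apply Theorem 2 with $\alpha=N^{-\tau/45}$ and $d=\lfloor N^{\tau/20}\rfloor$.

For (b), fix a small $\alpha>0$, and let $U$ be the span of the top $r=\lceil\alpha N\rceil$ eigenvectors of $J$. This subspace is uniformly distributed, and Theorem 2 applies with $d=\lfloor N^{1/20}/\log N\rfloor$. We have
$$J\succeq\lambda_r(J)P_U-\|J\|(I-P_U).$$
By (18) and the semicircle law, the SoS value is at least $(2-o_\alpha(1))N$ with high probability. Now let $\alpha\to0$. $\square$

## 8. Limits of the extension theorem

**A lower bound on the spectrum is necessary.** Let $n$ be a power of 4 and $e=\mathbf 1/\sqrt n\in\mathbb R^n$. Let $H$ be the $n\times n$ tensor power of $\frac12\mathbf 1\mathbf 1^\top-I_4$. It is orthogonal, has entries $\pm n^{-1/2}$, and fixes $e$.

Take standard Gaussians $y_1,y_2,y_3$ with sum zero. Independently, take independent standard Gaussian vectors $\xi^1,\xi^2,\xi^3$ in $e^\perp$. Let $M$ be the covariance matrix of the $6n$ coordinates of
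$$x^l=\xi^l+y_le,\qquad\tilde x^l=\sqrt{\tfrac n{n-1}}\,H\xi^l\qquad(l=1,2,3).$$
This is a correlation matrix with norm at most 3 and off-diagonal entries $O(n^{-1/2})$.

Suppose $M$ extended to degree 4, and regard $y_l$ as the linear form $\langle e,x^l\rangle$. If a linear form $\ell$ has $\tilde{\mathbb E}[\ell^2]=0$, then $\tilde{\mathbb E}[(\ell x_i)^2]=0$ for every coordinate $x_i$. So the linear relations above may be used inside quadratic polynomials, modulo null vectors of the moment form. They give
$$n\equiv\|\tilde x^l\|^2\equiv\tfrac n{n-1}(n-y_l^2).$$
Hence $y_l^2\equiv1$ and $2y_1y_2\equiv y_3^2-y_1^2-y_2^2\equiv-1$. Then $\tilde{\mathbb E}[y_1^2y_2^2]$ equals both $1$ and $\frac14$, a contradiction.

**Polynomial degree is the right order of growth.** For a small constant $c>0$ and a random subspace $U$ of dimension $\lceil cN\rceil$, every Boolean vector has $x^\top P_Ux\le0.7N$ with high probability [MRX, §1.1]. Take $\alpha=0.1$ in (18). The resulting $M$ has $L=O(1)$, $\varepsilon=O(\sqrt{(\log N)/N})$ and $\operatorname{Tr}(P_UM)\ge0.8N$. It does not extend to degree $2N$, because pseudoexpectations of that degree are true expectations.

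So for fixed small $\alpha$ and large $L$, the best degree that can be guaranteed lies between $\Omega(\varepsilon^{-1/10})$ and $\varepsilon^{-2-o(1)}$. We have not optimized the exponent $1/10$, and its true value remains open.
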